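# A Quantum Interior-Point Algorithm for Linear Programming with Nearly Optimal Query Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a hybrid quantum-classical interior-point algorithm for linear programs with $n$ variables and $m\ge n$ constraints. It outputs a classical description of an $\epsilon$-accurate solution after $O(L\sqrt{mn}\log^3(mL))$ quantum queries to the rows of the constraint matrix, where $L=\log_2(2nR/\epsilon)$ and $R$ bounds the variables. On dense matrices it takes time $\tilde O(L(\sqrt m\,n^{3/2}+n^{\omega+1/2}))$, with $\omega$ the matrix multiplication exponent. Neither bound involves a condition number. Up to logarithmic factors, the best previous quantum bounds with logarithmic dependence on the precision were $\sqrt m\,n$ row queries and time $\sqrt m\,n^2+n^3$. Our query bound matches the known $\Omega(\sqrt{mn})$ lower bound up to logarithmic factors, as conjectured by Apers and Gribling. The method multiplies the terms of a Lewis-weight barrier by heavy-tailed random numbers. Few constraints then influence the central path at any time, and only $O(k^2)$ new ones are expected to do so after $k$ steps. This lets us amortize Grover search along the path.

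## I. INTRODUCTION

Linear Programming asks for the minimum of a linear function over a polyhedron. In fitting, classification and many other applications the constraints far outnumber the variables. A classical algorithm must then inspect essentially every constraint, although at most $n$ of them determine the optimum. We determine, up to logarithmic factors, how many inspections a quantum computer needs.

Given $A\in[-1,1]^{m\times n}$, $b\in[-1,1]^m$, $c\in[-1,1]^n$ and $R\ge1$, with $m\ge\max(n,2)$, the problem is

$$\text{minimize } c^Tx\quad\text{subject to}\quad Ax\ge b,\quad 0\le x\le R\mathbf 1. \tag{1}$$

Let $\mathrm{OPT}$ be its value, which is $+\infty$ if (1) is infeasible. For $0<\epsilon\le1$, an *$\epsilon$-solution* is a point $0\le x\le R\mathbf 1$ with $Ax\ge b-\epsilon\mathbf 1$ and $c^Tx\le\mathrm{OPT}+\epsilon$. We write $L=\log_2(2nR/\epsilon)$, and $\tilde O$ hides factors polylogarithmic in $m$ and $L$.

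A *row query* returns $(A_i,b_i)$ for an index $i$ that may be in superposition. It costs $n+1$ *entry queries*. Time counts entry queries, gates, arithmetic operations (including roots, exponentials and logarithms), and accesses to a classical-write, quantum-read memory (QRAM). We do not analyze the bit length of intermediate numbers, which has no effect on query counts. Finally, $\omega>2$ is any exponent for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations, for instance $\omega=2.372$.

### A. Background on Linear Programming

Polynomial-time interior-point methods go back to Karmarkar [2]. Lee and Sidford [3] reduced the number of iterations to about $\sqrt n$ with a barrier based on Lewis weights. Tall dense programs can now be solved classically in time about $mn+n^{2.5}$ [4].

The first quantum interior-point methods are due to Kerenidis and Prakash [5] and to Casares and Martin-Delgado [1]. They solve each Newton system with a quantum linear system algorithm and read the result by tomography. The bound of [1] is at least linear in $m$, and it contains the condition number $\kappa$ of those systems and a factor $\epsilon^{-2}$. Iterative refinement later made the dependence on the precision logarithmic, but a condition number remains [6]. Multiplicative-weights methods [7, 8] scale well with the dimensions but polynomially with $1/\epsilon$.

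Apers and Gribling [9] avoided both problems for tall programs, using about $\sqrt m\,n^5$ row queries. They also observed that the cutting-plane method of [10], with Grover search as its separation oracle, needs only about $\sqrt m\,n$. To our knowledge this has remained the best bound. Quantum versions of Clarkson's algorithm [11] return exact optima with about $\sqrt m\,n^3$ row queries [12], and $\sqrt m\,n^2$ is reported in [13].

In the other direction, $\Omega(\sqrt m\,n^{3/2})$ entry queries, and hence $\Omega(\sqrt{mn})$ row queries, are necessary [7]. Apers and Gribling conjectured that the row bound is tight.

| Algorithm | Row queries | Time, dense $A$ |
|---|---|---|
| Classical interior point [4] | $m$ | $mn+n^{2.5}$ |
| Quantum predictor-corrector [1] | whole input preloaded | $\sqrt n\,(n+m)\,\Phi\,\kappa\,\epsilon^{-2}$ |
| Quantum Lewis-weight method [9] | $\sqrt m\,n^5$ | $\sqrt m\,\mathrm{poly}(n)$ |
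| Cutting planes with Grover search [9, 10] | $\sqrt m\,n$ | $\sqrt m\,n^2+n^3$ |
| **This algorithm** | $\sqrt{mn}$ | $\sqrt m\,n^{3/2}+n^{\omega+1/2}$ |
| Quantum lower bound [7] | $\sqrt{mn}$ | $\sqrt m\,n^{3/2}$ |

TABLE I. Complexities for $m\ge n$, omitting logarithmic and bit-length factors. $\Phi$ bounds the Frobenius norm of the Newton systems in [1].

### B. Our algorithm

**Theorem 1.** *There is a quantum algorithm that, with probability at least $2/3$, either outputs an $\epsilon$-solution of (1) or correctly reports that (1) is infeasible. It makes*

$$O\big(L\sqrt{mn}\,\log^3(mL)\big)$$

*row queries and takes time*

$$\tilde O\big(L(\sqrt m\,n^{3/2}+n^{\omega+1/2})\big).$$

*If the rows are supplied as lists of at most $r\ge1$ nonzero entries, the term $\sqrt m\,n^{3/2}$ becomes $r\sqrt{mn}$.*

No initial feasible point is needed. If (1) is strictly feasible, the output can be made exactly feasible (Sec. II C). Up to logarithmic factors, the theorem has three consequences:

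1. The row-query complexity of Linear Programming is $\sqrt{mn}$ and the entry-query complexity is $\sqrt m\,n^{3/2}$, for all $m\ge n$.
2. The running time is optimal when $m\ge n^{2\omega-2}$, so in particular when $m\ge n^{2.75}$.
3. The running time beats the classical bound of [4] when $m\gg n^{\omega-1/2}$. The cutting-plane approach needs $m\gg n^2$.

The idea is as follows. A Lewis-weight method takes about $\sqrt n$ steps. Finding $n$ important rows afresh in each step costs $\sqrt{mn}$ queries per step, which is no better than cutting planes. We instead fix, once and for all, a random multiplier for each term of the barrier. All but $\tilde O(n)$ rows then have negligible weight at any given point of the path. Moreover, only $O(k^2)$ rows are expected to rise through a given weight threshold in $k$ steps.

Grover search finds those rows with about $k\sqrt m$ queries. If we search once every $k$ steps, the cost is $\sqrt m$ per step whatever the value of $k$. We do this for every power of two up to about $\sqrt n$, with lower thresholds for larger $k$. We follow the central path of the perturbed barrier itself, so no gradient has to be estimated from samples.

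Several ingredients come from earlier work. Without the multipliers, our barrier is that of Lee and Sidford [3], written with the determinant formulation of Lewis weights [14]. Comparing an exponential perturbation with a shifted copy of itself is a familiar argument in online learning [15] and graph decomposition [16]. Updating $4^j$ items every $2^j$ steps is the schedule of classical robust interior-point methods [17, 18]. Grover search over sketched leverage scores comes from [19, 9], and amortization along the path is proposed as an open direction in [9]. What is new is the perturbed path, the counting bound for it (Theorem 3), and the resulting algorithm.

### C. Structure of the paper

Section II describes the classical path-following method: its initialization, main loop and termination. Section III shows how a quantum computer supplies the rows that this method needs, and analyzes the complexity and the probability of failure. Appendices A and B contain the calculations for Sec. II, Appendix C the lower bound, and Appendix D a summary of the algorithm.

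## II. THE PATH-FOLLOWING ALGORITHM

After dividing $x$, $b$ and $\epsilon$ by $R$, we may assume $R=1$. We add one variable and set $d=n+1$ and $K=20d$. With $x=(x',x_d)$, define

$$P=\{x\in[0,1]^d:\ Ax'+Kx_d\mathbf 1\ge b\},\qquad \hat c=(c,\Gamma),\qquad \Gamma=Kd/\epsilon .$$

We will minimize $\hat c^Tx$ over $P$. This polytope has $m$ *data rows*, numbered $1,\dots,m$, and $2d$ *box rows*. Write all of them as $s_i(x)=a_i^Tx-b_i\ge0$.

**Parameters.** Let $G=\lceil\log_2m\rceil$ and $J=\lceil\frac12\log_2d\rceil$. Let $\Lambda$ be the least power of two that is at least $G+4J+12$, so $\Lambda\ge32$. Put

$$q=2\Lambda(G+1),\qquad \eta=\frac1{300q},\qquad B=\lceil\ln(60q)\rceil,\qquad T_j=B+G+10+4j\quad(0\le j\le J).$$

Then $128\le q=O(\log^2m)$, $m\le e^{q/64}$ and $60q\le e^B\le164q$.

**Offsets.** Every box row has offset $\theta_i=q$. The data rows have independent offsets $\theta_i=\Lambda\gamma_i+\nu_i$. Here $\gamma_i$ is the number of leading zeros in a string of $G$ fair bits, and $\nu_i$ is uniform on $\{0,\dots,\Lambda-1\}$. Thus $0\le\theta_i<q/2$, and for integers $0\le u<\Lambda G$ and $0\le\Delta\le\Lambda$,

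$$\Pr[\theta_i=u]\le2\Pr[\theta_i=u+\Delta],\qquad \Pr[\theta_i\ge\Lambda G]\le1/m. \tag{2}$$

**Barrier.** Let $\mathcal D$ be the set of pairs $z=(x,M)$, with $x$ in the interior of $P$ and $M$ a positive definite $d\times d$ matrix. One may think of $M$ as an ellipsoid around $x$. Define

$$\ell_i(z)=\frac{a_i^TMa_i}{s_i(x)^2},\qquad \sigma_i(z)=e^{\theta_i}\ell_i(z)^q,\qquad g_i(z)=\ln\sigma_i(z).$$

We call $\sigma_i$ the *weight* of row $i$. For $v\in\mathbb R^d$ let

$$F_v(z)=v^Tx-\ln\det M+\frac1q\sum_i\sigma_i(z). \tag{3}$$

For a direction $\zeta=(h,Y)$ with $Y$ symmetric, $\lambda_i(\zeta)$ denotes the derivative of $\ln\ell_i$ along $\zeta$. We use the norms

$$\|\zeta\|_z^2=h^TM^{-1}h+\|M^{-1/2}YM^{-1/2}\|_F^2,\qquad |v|_M^2=v^TMv .$$

A point $z$ is *$\beta$-balanced* if

$$e^{-\beta}M^{-1}\preceq H(z)\preceq e^{\beta}M^{-1},\qquad\text{where } H(z)=\sum_i\sigma_i\frac{a_ia_i^T}{a_i^TMa_i}.$$

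The next three lemmas hold for all real offsets in $[0,q]$. They are proved in Appendix A. The Hessian $D^2F$ does not depend on $v$.

**Lemma 1 (curvature).** *At a $\frac1{10}$-balanced point, $\ell_i\le9/8$ and $\lambda_i(\zeta)^2\le6\|\zeta\|_z^2$ for all $i$, and*

$$\tfrac1{10}\|\zeta\|_z^2+(q-1)\sum_i\sigma_i\lambda_i(\zeta)^2\ \le\ D^2F[\zeta,\zeta]\ \le\ 7q\|\zeta\|_z^2 .$$

**Lemma 2 (nearby points).** *Let $z$ be $\beta$-balanced with $\beta\le\frac1{10}$, and let $\rho=\|z'-z\|_z\le\frac1{100}$. Then $z'$ lies in $\mathcal D$ and is $(\beta+4q\rho)$-balanced. Moreover, $|g_i(z')-g_i(z)|\le4q\rho$ for all $i$, and*

$$(1-\rho)\|\cdot\|_{z'}\le\|\cdot\|_z\le(1+\rho)\|\cdot\|_{z'}.$$

**Lemma 3 (centers).** *$F_v$ has a unique critical point, called its center, which depends smoothly on $v$ and $\theta$. The center is $0$-balanced and satisfies*

$$\sum_i\sigma_i=d,\qquad \ell_i\le1,\qquad |v|_M\le2\sqrt d,\qquad v^Tx\le\min_{y\in P}v^Ty+2d .$$

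### A. Initialization

Put $V=n+\Gamma$ and

$$t(\tau)=\frac1V\left(e^{\eta\tau/(30\sqrt d)}-1\right),\qquad N=\left\lceil\frac{30\sqrt d}{\eta}\ln\Big(1+\frac{3dV}{\epsilon}\Big)\right\rceil=O(q\sqrt d\,L).$$

The *central path* $z_\tau$, $0\le\tau\le N$, consists of the centers of $F_{t(\tau)\hat c}$. The schedule $t(\tau)$ does not depend on the offsets. We will compute points $\tilde z_k=(\tilde x_k,\tilde M_k)$, for $k=0,\dots,N$, such that

$$\|\tilde z_k-z_k\|_{z_k}\le\eta. \tag{4}$$

The first of these requires no queries.

**Lemma 4.** *The point $\tilde z_0=(\frac12\mathbf 1,\mu I)$ with $4\mu=e^{-1}2^{-1/q}$ satisfies (4).*

The proof is in Appendix B.

### B. Main loop

The path moves slowly, and so does its vector of weights.

**Lemma 5 (speed).** *For every choice of offsets, $\|z_{k+1}-z_k\|_{z_k}\le2\eta$ and*

$$\sum_i\Big(\sqrt{\sigma_i(z_\tau)}-\sqrt{\sigma_i(z_{\tau'})}\Big)^2\le\frac{q\eta^2}{100}(\tau-\tau')^2 .$$

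*Proof.* Since $\ell_i\le1$ at a center, the ellipsoid $\{x+h:h^TM^{-1}h\le1\}$ lies in $P\subseteq[0,1]^d$. Hence $|\hat c|_M\le V/2$. Lemma 3 also gives $t|\hat c|_M\le2\sqrt d$. For $v=t(\tau)\hat c$ we obtain

$$|\dot v|_M=\frac{\eta}{30\sqrt d}\Big(t+\frac1V\Big)|\hat c|_M\le\frac\eta{10}.$$

Differentiating the equation $DF_v=0$ gives $D^2F[\dot z,\dot z]=-\dot v^T\dot x\le\frac\eta{10}\|\dot z\|_z$. By Lemma 1, $\|\dot z\|_z\le\eta$ and

$$(q-1)\sum_i\sigma_i\lambda_i(\dot z)^2\le\frac{\|\dot z\|_z(\eta-\|\dot z\|_z)}{10}\le\frac{\eta^2}{40}.$$

The derivative of $\sqrt{\sigma_i}$ is $\frac q2\sqrt{\sigma_i}\,\lambda_i(\dot z)$. The vector $\sqrt\sigma$ therefore has squared speed at most $q^2\eta^2/(160(q-1))\le q\eta^2/100$, which proves the second claim.

The bound $\|\dot z\|_z\le\eta$ implies $\dot M\preceq\eta M$. So $\|\cdot\|_{z_k}\le e^\eta\|\cdot\|_{z_\tau}$ for $\tau\in[k,k+1]$, and integration gives the first claim. ∎

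The algorithm stores a *working set* $S$ of rows, which always includes the box rows. Iteration $k$ consists of two steps.

*Search step.* Update $S$ so that

$$S\supseteq\{i:\ g_i(z_k)\ge-T_0+1\}. \tag{5}$$

This is the quantum part, described in Sec. III.

*Corrector step.* Start at $(x,M)=\tilde z_k$. Apply the following simultaneous update $264q$ times, and call the result $\tilde z_{k+1}$:

$$\begin{aligned}x&\leftarrow x-\frac1{8q}\tilde M_k\Big(t(k+1)\hat c-2\sum_{i\in S}\sigma_i\frac{a_i}{s_i}\Big),\\ M&\leftarrow M-\frac1{8q}\tilde M_k\Big(\sum_{i\in S}\sigma_i\frac{a_ia_i^T}{a_i^TMa_i}-M^{-1}\Big)\tilde M_k .\end{aligned} \tag{6}$$

This is gradient descent on (3) in the norm $\|\cdot\|_{\tilde z_k}$, with the rows outside $S$ left out.

**Lemma 6.** *If (4) and (5) hold for $k$, then (4) holds for $k+1$.*

The proof is in Appendix B.

### C. Termination

Lemma 3, inequality (4) and $t(N)\ge3d/\epsilon$ give

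$$\hat c^T\tilde x_N\le\min_P\hat c^Tx+\frac{2d+2\sqrt d\,\eta}{t(N)}\le\mathrm{OPT}+\epsilon. \tag{7}$$

Here we used that $(x^*,0)\in P$ for any optimal solution $x^*$ of (1).

Write $\tilde x_N=(x',x_d)$, which is a point of $P$. If $Kx_d\le\epsilon$, we output $x'$. It satisfies $Ax'\ge b-\epsilon\mathbf 1$, and $c^Tx'\le\mathrm{OPT}+\epsilon$ by (7).

Otherwise we report infeasibility. This is correct: if (1) is feasible, then (7) gives $\Gamma x_d\le c^T(x^*-x')+\epsilon\le d$, that is, $Kx_d\le\epsilon$.

**Exact feasibility.** In the original scaling, suppose we know $\gamma\in(0,1]$ such that some $\bar x$ in the box has $A\bar x\ge b+\gamma\mathbf 1$. The point $\bar x$ need not be known. Let $\epsilon'=\epsilon\gamma/(2nR)$, and solve the program with constraints $\frac12Ax\ge\frac12(b+\epsilon'\mathbf 1)$ to accuracy $\epsilon'/2$. The output satisfies $Ax\ge b$.

The point $(1-\epsilon'/\gamma)x^*+(\epsilon'/\gamma)\bar x$ is feasible for the tightened program and has value at most $\mathrm{OPT}+\epsilon/2$. So the output has value at most $\mathrm{OPT}+\epsilon$. The only cost is that $L$ becomes $O(L+\log(1/\gamma))$.

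## III. THE QUANTUM ALGORITHM

It remains to maintain (5) with few queries. We use three known results.

**Theorem 2.**

*(a) [20] If an unknown number $X\ge1$ of $m$ items are marked, a quantum algorithm finds a marked item with an expected $O(\sqrt{m/X})$ evaluations of the marking test.*

*(b) [21] Fix $m$ vectors $w_i$ and $\alpha,\delta\in(0,1)$. A suitably scaled random sign matrix $\Pi$ with $O(\alpha^{-2}\log(m/\delta))$ rows satisfies $e^{-\alpha}|w_i|^2\le|\Pi w_i|^2\le e^{\alpha}|w_i|^2$ for all $i$, with probability at least $1-\delta$.*

*(c) [19] A quantum algorithm that runs in time $Q$ with query access to a uniformly random string can be simulated without the string, with the same output distribution, in time $\tilde O(Q)$ using QRAM.*

The simulation in (c) substitutes a $2Q$-wise independent string for the random one, so it makes no additional input queries.

Part (a) lets us list all marked items. Cut off each run after $O(\sqrt m)$ evaluations, so that it succeeds with probability at least $1/2$ whenever a marked item remains. Unmark each item found, and stop after $\lceil\log_2(m/\delta)\rceil$ consecutive unsuccessful runs. All $X$ items are found with probability at least $1-\delta$. Summing $\sqrt{m/X'}$ over $X'\le X$, the expected number of evaluations is

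$$O\big(\sqrt{mX}+\sqrt m\log(m/\delta)\big). \tag{8}$$

### A. The number of relevant constraints

Lemma 5 limits how many rows can acquire a *large* weight in a short time. It says little about weights near $1/m$, yet those decide membership in $S$. The offsets transfer the bound from large weights to small ones. The reason is that raising the offset of a light row multiplies its weight almost exactly as if the center did not move.

**Lemma 7 (changing one offset).** *Fix $v$ and all offsets but $\theta_i$. Let $\sigma_i$ be the weight of row $i$ at the center. Let $\sigma_i^+$ be its weight at the new center after $\theta_i$ is increased by $\Delta\ge0$, staying within $[0,q]$. Then*

$$\frac{e^{-\Delta}}{\sigma_i}\le\frac1{\sigma_i^+}\le\frac{e^{-\Delta}}{\sigma_i}+60q .$$

*Proof.* Let primes denote derivatives with respect to $\theta_i$ along the curve of centers. Differentiating $DF_v=0$ gives $D^2F[z',\zeta]=-\sigma_i\lambda_i(\zeta)$ for all $\zeta$. Taking $\zeta=z'$ and using Lemma 1,

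$$-\sigma_i\lambda_i(z')\ge\tfrac1{10}\|z'\|_z^2\ge\tfrac1{60}\lambda_i(z')^2 .$$

Hence $-60\sigma_i\le\lambda_i(z')\le0$, and $g_i'=1+q\lambda_i(z')$ lies in $[1-60q\sigma_i,\,1]$. It follows that $0\le(e^{\theta_i}/\sigma_i)'\le60q\,e^{\theta_i}$. Integrating over an interval of length $\Delta$ proves the claim. ∎

**Theorem 3.** *Let $T$ be an integer with $B\le T\le B+\Lambda$, and let $\tau,\tau'\in[0,N]$. In expectation over the offsets:*

*(a) at most $700qd$ data rows have $g_i(z_\tau)\ge-T$;*

*(b) at most $(\tau-\tau')^2+1$ data rows have both $g_i(z_\tau)\ge-T$ and $g_i(z_{\tau'})\le-T-2$.*

*Proof.* Put $\Delta=T-B$. Let $E_i$ be the set of offset vectors $\theta$ for which row $i$ is counted. We will find sets $E_i'$ such that $\theta+\Delta e_i\in E_i'$ whenever $\theta\in E_i$ and $\theta_i<\Lambda G$.

The map $\theta\mapsto\theta+\Delta e_i$ is injective. By (2) and independence, $\Pr[E_i]\le2\Pr[E_i']+1/m$. Summing over $i$,

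$$\mathbb E\,\#\{i:\theta\in E_i\}\le2\max_\theta\#\{i:\theta\in E_i'\}+1. \tag{9}$$

(a) If $\sigma_i(z_\tau)\ge e^{-T}$, Lemma 7 gives $1/\sigma_i^+\le e^B+60q\le2e^B$. So we may take $E_i'=\{\sigma_i(z_\tau)\ge e^{-B}/2\}$. The weights sum to $d$, so each $\theta$ lies in at most $2e^Bd$ of these sets. The right side of (9) is at most $4e^Bd+1\le700qd$.

(b) If in addition $\sigma_i(z_{\tau'})\le e^{-T-2}$, the other inequality of Lemma 7 bounds the new weight at $\tau'$ by $e^{-B-2}$. So we may take

$$E_i'=\{\sigma_i(z_\tau)\ge e^{-B}/2\ \text{ and }\ \sigma_i(z_{\tau'})\le e^{-B-2}\}.$$

On $E_i'$, the square roots of the two weights differ by at least $(2^{-1/2}-e^{-1})e^{-B/2}\ge e^{-B/2}/3$. By Lemma 5, each $\theta$ lies in at most

$$9e^B\,\frac{q\eta^2}{100}(\tau-\tau')^2\le\tfrac12(\tau-\tau')^2$$

of these sets. Now apply (9). ∎

The theorem concerns the exact path, which depends only on the input and the offsets. The adaptive choices of the algorithm therefore do not affect it.

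### B. The search step and its data structure

The *level* $j(k)$ of iteration $k$ is the largest $j\le J$ such that $2^j$ divides $k$. In particular $j(0)=J$. Set $\delta=1/(50N)$. The search step proceeds as follows.

1. If $j(k)=J$, reset $S$ to the box rows.
2. Factor $\tilde M_k=C^TC$. Draw a fresh matrix $\Pi$ from Theorem 2(b) with $\alpha=1/(2q)$. Store $\Pi C$ and $\tilde x_k$ in QRAM, together with a search tree for $S$.
3. Mark a data row $i$ if $i\notin S$ and
$$\hat g_i:=\theta_i+q\ln\frac{|\Pi Ca_i|^2}{s_i(\tilde x_k)^2}\ \ge\ -T_{j(k)} .$$
4. List all marked rows as in (8), read them, and add them to $S$.

The matrix $\Pi C$ has $\tilde O(1)$ rows. One evaluation of the marking test thus takes $O(1)$ row queries and time $\tilde O(n)$, or $\tilde O(r)$ for sparse rows.

We say that an iteration *fails* if its sketch $\Pi$ violates Theorem 2(b) for the vectors $Ca_i$, or if the listing misses a marked row.

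Suppose that (4) holds and iteration $k$ does not fail. The sketch gives $|\hat g_i-g_i(\tilde z_k)|\le\frac12$, and Lemma 2 gives $|g_i(\tilde z_k)-g_i(z_k)|\le\frac12$. Consequently,

$$\begin{aligned}&\text{every marked row has } &&g_i(z_k)\ge-T_{j(k)}-1,\\ &\text{every row left outside } S\text{ has } &&g_i(z_k)<-T_{j(k)}+1 .\end{aligned} \tag{10}$$

The second statement implies (5). By Lemmas 4 and 6 and induction, (4) holds until the first failure. If no iteration fails, the output is correct by Sec. II C.

### C. Complexity

We count the cost incurred before the first failure. For each $k$ we bound the number of marked rows by a quantity $X_k$ that depends only on the input and the offsets. The thresholds $T=T_j+1$ satisfy $B\le T\le B+\Lambda$, so Theorem 3 applies to them.

*Level $J$.* Let $X_k$ be the number of data rows with $g_i(z_k)\ge-T_J-1$. By (10) it bounds the number of marked rows, and $\mathbb EX_k\le700qd$.

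*Level $j<J$.* Let $k'=k-2^j$. Iteration $k'$ has level at least $j+1$, and $S$ is not reset in iterations $k'+1,\dots,k$. A row marked at $k$ was therefore left outside $S$ at $k'$. By (10),

$$g_i(z_{k'})<-T_{j+1}+1=-(T_j+1)-2,\qquad g_i(z_k)\ge-(T_j+1).$$

Let $X_k$ be the number of data rows satisfying both inequalities. Theorem 3(b) gives $\mathbb EX_k\le4^j+1$.

**Queries.** Since $N\ge2^J$, at most $2N/2^j$ iterations have level $j$. By (8) and Jensen's inequality, the expected number of row queries is of order

$$\sqrt m\left(\sum_{j<J}\frac N{2^j}\sqrt{4^j+1}+\frac N{2^J}\sqrt{qd}+N\log(mN)\right)=O\big(N\sqrt m\log(mL)\big).$$

Here we used $2^J\ge\sqrt d$ and $J,\sqrt q=O(\log m)$. As $N=O(L\sqrt n\log^2m)$, this is $O(L\sqrt{mn}\log^3(mL))$.

**Time.** The marking tests take expected time $\tilde O(L\sqrt m\,n^{3/2})$ in total, or $\tilde O(Lr\sqrt{mn})$ for sparse rows.

Between consecutive resets there are at most $2^{J-j-1}$ iterations of level $j<J$. In any iteration the expected size of $S$ is therefore at most

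$$2d+700qd+\sum_{j<J}2^{J-j-1}(4^j+1)=O(qd).$$

One update (6) needs an inversion and a constant number of products involving $d\times d$ and $|S|\times d$ matrices. It costs $\tilde O(|S|d^{\omega-1})$. Preparing $\Pi C$ costs $\tilde O(d^\omega)$. Each iteration thus has expected classical cost $\tilde O(d^\omega)$, for a total of $\tilde O(Ln^{\omega+1/2})$.

### D. Probability of failure

Given no earlier failure, an iteration fails with probability at most $2\delta$. Some iteration therefore fails with probability at most $2N\delta=1/25$.

We abort as soon as the number of row queries or the time exceeds twenty times the corresponding bound of Sec. III C. By Markov's inequality, the probability of aborting with no previous failure is at most $1/10$. The algorithm thus meets both bounds in the worst case and succeeds with probability greater than $2/3$.

Finally, drawing all $m$ offsets explicitly would take too long. Each offset is a function of its own block of $G+\log_2\Lambda$ bits of a uniformly random string, and the algorithm only needs query access to that string. Theorem 2(c) removes the string at polylogarithmic cost in time. This proves Theorem 1. ∎

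## IV. CONCLUSIONS

A quantum computer can solve a linear program with $m\ge n$ constraints to high accuracy with about $\sqrt{mn}$ row queries, and this is optimal up to logarithmic factors. The bound of [1] contains a condition number, a factor $\epsilon^{-2}$ and at least linear growth in $m$, and ours has none of these. Against the best previous high-accuracy bound, we save a factor $\sqrt n$ in queries and improve both terms of the running time.

The result has limits. For nearly square programs, the term $n^{\omega+1/2}$ exceeds the best classical running time, and methods based on linear system solvers [1, 6] can be faster on well-conditioned instances. Reducing this term to $n^{2.5}$ would make the bound no worse than that of [4] for any $m\ge n$. We also do not know whether the factor $L$ is necessary: the exact algorithms [12, 13] avoid it at the price of higher powers of $n$. The constants have not been optimized, and the analysis is purely asymptotic.

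## Appendix A: Calculation of the derivatives of the barrier

A linear change of variables makes $M=I$ at the point under study. It changes $F_v$ by a constant and preserves $\ell_i$, $\sigma_i$, the local norms and balancedness. For $\zeta=(h,Y)$ put

$$u_i=\frac{a_i}{|a_i|},\qquad y_i=u_i^TYu_i,\qquad \xi_i=\frac{a_i^Th}{s_i}=\sqrt{\ell_i}\,u_i^Th .$$

Then $H=\sum_i\sigma_iu_iu_i^T$. Along $\zeta$, the function $\ln\ell_i$ has first derivative $\lambda_i=y_i-2\xi_i$ and second derivative $2\xi_i^2-y_i^2$. Hence

$$DF_v[\zeta]=v^Th-\operatorname{tr}Y+\sum_i\sigma_i\lambda_i, \tag{A1}$$

$$D^2F[\zeta,\zeta]=\|Y\|_F^2+\sum_i\sigma_i\big(q\lambda_i^2+2\xi_i^2-y_i^2\big). \tag{A2}$$

**Proof of Lemma 1.** We have $\frac78I\preceq H\preceq\frac98I$. So $\sigma_i\le9/8$, and $\ell_i\le9/8$ because $\theta_i\ge0$. Also

$$\sum_i\sigma_iy_i^2\le\sum_i\sigma_i|Yu_i|^2=\operatorname{tr}(YHY)\le\tfrac98\|Y\|_F^2,\qquad \sum_i\sigma_i\xi_i^2\le\tfrac{81}{64}|h|^2. \tag{A3}$$

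By Cauchy–Schwarz, $\lambda_i^2\le5(y_i^2+\xi_i^2)\le6\|\zeta\|_z^2$. The first of these inequalities and (A3) bound (A2) by $(2.6+6.4q)\|\zeta\|_z^2\le7q\|\zeta\|_z^2$.

For the lower bound, $y_i^2=(\lambda_i+2\xi_i)^2\le5(\lambda_i^2+\xi_i^2)$. This gives

$$q\lambda_i^2+2\xi_i^2-y_i^2\ge(q-1)\lambda_i^2+\xi_i^2-\tfrac45y_i^2 .$$

By (A3),

$$D^2F[\zeta,\zeta]\ge\tfrac1{10}\|Y\|_F^2+\sum_i\sigma_i\xi_i^2+(q-1)\sum_i\sigma_i\lambda_i^2 .$$

A row with $\sigma_i\ge e^{-q}$ has $\ell_i\ge e^{-2}$, because $\theta_i\le q$. The other rows have total weight at most $(m+2d)e^{-q}\le1/8$. Therefore

$$\sum_i\sigma_i\xi_i^2\ge e^{-2}\big(\tfrac78-\tfrac18\big)|h|^2\ge\tfrac1{10}|h|^2 .$$

This completes the lower bound. ∎

**Proof of Lemma 2.** We have $(1-\rho)M\preceq M'\preceq(1+\rho)M$, which gives the comparison of norms. The relative change of $s_i$ is $|\xi_i|\le\sqrt{9/8}\,\rho<1$, so $z'\in\mathcal D$.

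The logarithms of $a_i^TMa_i$ and $s_i$ change by at most $1.02\rho$ and $1.1\rho$, respectively. Hence $g_i$ changes by at most $3.3q\rho$. Each coefficient of $H$ changes by a factor within $e^{\pm(3.3q+1.02)\rho}$, and $M^{-1}$ changes by a factor within $e^{\pm1.02\rho}$ in the semidefinite order. The two exponents sum to at most $4q\rho$. ∎

**Proof of Lemma 3.** *Existence.* The box rows give $\sum_i\sigma_i\ge(\operatorname{tr}M/d)^q$. On a sublevel set of $F_v$, therefore, $M$ is bounded above. It follows that $\det M$ is bounded away from zero and that the weights are bounded. So $M$ stays away from singular matrices and the slacks stay away from zero. The sublevel sets are compact, and a minimizer exists.

*Identities.* By (A1), a point is critical exactly when

$$H=M^{-1},\qquad v=2\sum_i\sigma_i\,a_i/s_i .$$

In coordinates with $M=I$, the first equation gives $\sum_i\sigma_i=d$ and $\sigma_i\le1$, hence $\ell_i\le1$. The second gives

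$$v^Th=2\sum_i\sigma_i\xi_i\le2\sqrt d\,\Big(\sum_i\sigma_i\xi_i^2\Big)^{1/2}\le2\sqrt d\,|h| ,$$

so $|v|_M\le2\sqrt d$. For $y\in P$ it also gives

$$v^T(x-y)=2\sum_i\sigma_i\Big(1-\frac{s_i(y)}{s_i(x)}\Big)\le2d .$$

*Uniqueness.* Any two points of $\mathcal D$ are joined by a curve on which $x$ is affine in a parameter $u$ and $M=Ce^{uE}C^T$, with $C$ invertible and $E$ diagonal. Along this curve $\ln\det M$ is affine, while $\ln(a_i^TMa_i)$ and $-\ln s_i$ are convex. Thus each $\sigma_i$ is convex along the curve, and so is $F_v$.

If both endpoints were critical and distinct, $F_v$ would be constant on the curve. This is impossible, since by Lemma 1 every critical point is a strict local minimum. The Hessian at the center is nonsingular, so smoothness follows from the implicit function theorem. ∎

## Appendix B: Convergence of the algorithm

**Proof of Lemma 4.** At $\tilde z_0$ each box row has $\ell_i=4\mu$ and $\sigma_i=1/2$. These rows contribute exactly $M^{-1}$ to $H$, and their terms in (A1) cancel $-\operatorname{tr}Y$.

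A data row has $s_i\ge9d$ and $|a_i|^2\le401d^2$. So $\ell_i\le\frac{401}{324}\cdot4\mu\le e^{-3/4}$, and $\sigma_i\le e^{-q/4}$ because $\theta_i<q/2$. The data rows have total weight at most $me^{-q/4}\le e^{-15q/64}\le10^{-6}/q$.

Hence $\tilde z_0$ is $10^{-6}$-balanced, and Lemma 1 gives $|DF_0[\zeta]|\le3\cdot10^{-6}\|\zeta\|_{\tilde z_0}/q$ there.

Consider the ball of radius $\eta/2$ around $\tilde z_0$ in the norm $\|\cdot\|_{\tilde z_0}$. On it, Lemmas 1 and 2 give $D^2F[\zeta,\zeta]\ge\frac1{11}\|\zeta\|_{\tilde z_0}^2$. On its boundary,

$$F_0(z)-F_0(\tilde z_0)\ge\frac{\eta^2}{88}-\frac{3\cdot10^{-6}}q\cdot\frac\eta2>0 .$$

The ball therefore contains a critical point in its interior. By Lemma 3 this point is $z_0$, and the comparison of norms in Lemma 2 gives (4). ∎

**Proof of Lemma 6.** Write $F=F_{t(k+1)\hat c}$ and $\|\cdot\|=\|\cdot\|_{\tilde z_k}$, and take gradients with respect to this norm. Let $\mathcal B=\{z:\|z-z_{k+1}\|\le4\eta\}$.

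By (4) and Lemmas 2 and 5, $\tilde z_k\in\mathcal B$, and every $z\in\mathcal B$ has $\|z-z_k\|_{z_k}\le7\eta$. Since $28q\eta\le1/10$, Lemma 2 shows that each such $z$ is $\frac1{10}$-balanced and has $|g_i(z)-g_i(z_k)|\le\frac1{10}$. It also shows that $\|\cdot\|_z$ and $\|\cdot\|$ agree within a factor $1.001$. By Lemma 1,

$$\tfrac1{11}\|\zeta\|^2\le D^2F[\zeta,\zeta]\le8q\|\zeta\|^2\quad\text{on }\mathcal B .$$

For $z\in\mathcal B$, average the Hessian over the segment from $z_{k+1}$ to $z$. This shows that the exact step $z\mapsto z-\nabla F(z)/(8q)$ multiplies the distance to $z_{k+1}$ by at most $1-1/(88q)$.

By (5), each omitted row has weight at most $e^{2-T_0}$ on $\mathcal B$. By (A1) and Lemma 1, leaving these rows out changes the gradient by a vector of norm at most

$$3m\,e^{2-T_0}\le\frac{3e^{-8}}{60q}\le\frac\eta{44}.$$

Let $\rho_l$ be the distance to $z_{k+1}$ after $l$ updates (6). Then $\rho_0\le4\eta$, and as long as the iterate is in $\mathcal B$,

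$$\rho_{l+1}\le\Big(1-\frac1{88q}\Big)\rho_l+\frac1{88q}\cdot\frac\eta4 .$$

By induction all iterates stay in $\mathcal B$, and $\rho_{264q}\le4e^{-3}\eta+\eta/4<\eta/2$. Passing to the norm at $z_{k+1}$ gives (4) for $k+1$. ∎

## Appendix C: The lower bound

The bound is due to van Apeldoorn, Gilyén, Gribling and de Wolf [7, Theorem 29]. We adapt their construction to confirm that it holds in the normalization (1), with $R=1$ and $\epsilon=1/n^2$, where $L=O(\log n)$.

Let $n\ge2$, $k=\lfloor n/2\rfloor$ and $p=\lfloor m/k\rfloor$. Given bits $Z_{ilj}$ with $i,j\le k$ and $l\le p$, consider

$$\text{minimize }\sum_iu_i\quad\text{subject to}\quad u_i+\frac1k\sum_jZ_{ilj}w_j\ge1\ \text{ for all }i,l,\qquad u,w\in[0,1]^k ,$$

padded with zero rows and columns. An optimum has $w=\mathbf 1$ and $u_i^*=1-\frac1k\min_l\sum_jZ_{ilj}$.

An $\epsilon$-solution has $u_i\ge u_i^*-\epsilon$ for all $i$, and $\sum_iu_i\le\sum_iu_i^*+\epsilon$. Hence $|u_i-u_i^*|\le k\epsilon\le1/(4k)$. It therefore determines every integer $\min_l\sum_jZ_{ilj}$, and so the value of $\mathrm{PARITY}_k\circ\mathrm{AND}_p\circ\mathrm{MAJ}_k$ on $Z$.

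The three functions have quantum query complexities $\Theta(k)$, $\Theta(\sqrt p)$ and $\Theta(k)$ [22]. Bounded-error quantum query complexity is multiplicative under composition of Boolean functions, up to constants [23, 24]. So $\Omega(k^2\sqrt p)=\Omega(\sqrt m\,n^{3/2})$ entry queries are needed, and therefore $\Omega(\sqrt{mn})$ row queries.

## Appendix D: Overall structure of the algorithm

**Initialization.**

1. Rescale to $R=1$. Compute $\hat c$ and the parameters of Sec. II.
2. Set up query access to the offsets using Theorem 2(c).
3. Set $\tilde z_0=(\frac12\mathbf 1,\mu I)$.

**Main loop.** For $k=0,\dots,N-1$, aborting if a budget of Sec. III D is exceeded:

1. Compute the level $j(k)$. If it equals $J$, reset $S$ to the box rows.
2. Sketch $\tilde M_k$ and write the sketch and $\tilde x_k$ to QRAM.
3. *Search step (quantum).* Add to $S$ every data row outside it with $\hat g_i\ge-T_{j(k)}$.
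4. *Corrector step (classical).* Apply (6) $264q$ times to obtain $\tilde z_{k+1}$.

**Termination.** Write $\tilde x_N=(x',x_d)$. If $Kx_d$ is at most the rescaled accuracy, output $Rx'$. Otherwise report that (1) is infeasible.
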